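\documentclass[12pt]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\def\ep{\varepsilon}
\def\La{\Lambda}
\def\D{\mathcal D}
\def\Z{\mathbb Z}
\DeclareMathOperator\re{Re}
\DeclareMathOperator\im{Im}
\newtheorem{thm}{Theorem}[section]
\numberwithin{equation}{section}

\begin{document}

\title{\bf Bounds for repeated values of the binomial coefficients and the Stirling numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In this paper, we prove that an integer $t\ge2$ occurs $O(\sqrt{\log t})$ times in Pascal's triangle. This saves a fixed power of $\log t$ in Singmaster's problem, and it improves unconditionally on the bound that Abbott, Erd\H{o}s and Hanson derived from Cram\'er's conjecture. We also prove that only $O((\log x)^2)$ of the first $x$ rows of Stirling numbers of the second kind attain their maximum twice; the previous bound was $O(x^{1/2+\delta})$. In both cases we truncate an expansion at a high order and continue it across the branch cut of the logarithm. The jump across the cut limits the number of integer points near the resulting curve.
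\end{abstract}

\section{Introduction}
The question of how often a combinatorial triangle can repeat a value has a long history. For $t\ge2$, let $N(t)$ be the number of integer pairs $1\le m<n$ with $\binom nm=t$. Singmaster \cite{Si} proved that $N(t)=O(\log t)$ and conjectured that $N(t)$ is bounded. Abbott, Erd\H{o}s and Hanson \cite{AEH} obtained $O(\log t/\log\log t)$, and showed that Cram\'er's conjecture on prime gaps would give $O((\log t)^{2/3+\delta})$ for every $\delta>0$. The best unconditional bound known to us is Kane's \cite{Kane},
\[
N(t)=O\left({\log t\,\log\log\log t\over(\log\log t)^3}\right).
\]
Matom\"aki, Radziwi\l\l, Shao, Tao and Ter\"av\"ainen \cite{MRSTT} proved the conjecture in the interior of the triangle, but their theorem does not lower the total count.

A related question concerns ties within a row. Erd\H{o}s \cite{Er} showed that each row $n\ge3$ of the unsigned Stirling numbers of the first kind has a single largest entry. Wegner \cite{We} conjectured the same for the Stirling numbers of the second kind $S(n,k)$. Call $n$ \emph{exceptional} if $\max_kS(n,k)$ is attained twice, and let $E(x)$ count the exceptional $n\le x$. Canfield and Pomerance \cite{CP} proved that $E(x)=O(x^{3/5+\delta})$, and Kemkes, Merlini and Richmond \cite{KMR} lowered the exponent to $1/2+\delta$. In this paper, we will show that
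\begin{equation}\label{main}
N(t)=O\big(\sqrt{\log t}\big)\qquad\text{and}\qquad E(x)=O\big((\log x)^2\big).
\end{equation}
The first estimate removes Cram\'er's conjecture from the theorem of \cite{AEH} and improves its exponent. We do not prove that $N(t)$ or $E(x)$ is bounded, so the two conjectures themselves are not settled here.

Both problems ask for the integer points near a transcendental curve. The determinant method of Bombieri and Pila \cite{BP} places such points on an algebraic curve, and the difficulty is to bound the number of intersections of the two curves. Kane compares $n$ with a polynomial in $m$, and for this he needs the sign of a high derivative. Polylogarithmic counts are known for the graphs of certain fixed functions \cite{BJ,Ma} and for Pfaffian sets \cite{BNZ}. However, our curves vary with a parameter, and the exponents in \eqref{main} require an intersection bound that is linear in the number of monomials.

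We obtain such a bound by an argument that resembles, in one respect, the ``branch cut'' technique of Shi, Nemes, Wang and Wong \cite{SNWW}. They estimate the remainders in the expansions of the Hermite polynomials, at every order of truncation, by moving a Cauchy integral onto the cut of the logarithm in the phase function. There the imaginary part of the phase is a known nonzero constant, and this keeps the denominator of the kernel away from zero. We need to keep the denominators in Lagrange's interpolation formula away from zero. A truncated expansion, unlike the function it approximates, can be carried across the cut many times. Each crossing adds $2\pi i$ to the logarithm, and so we obtain many well separated interpolation nodes. None of the theorems of \cite{SNWW} is needed.

Our starting points are the expansions
\begin{equation}\label{bin}
\log\binom nm=m\log n-\log m!-\sum_{j=1}^\infty{\sigma_j(m)\over jn^j},\qquad \sigma_j(m)=\sum_{i=0}^{m-1}i^j,
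\end{equation}
and
\begin{equation}\label{stir}
S(n,k)={k^n\over k!}\sum_{j=0}^k(-1)^j\binom kj\left(1-{j\over k}\right)^n.
\end{equation}
They lead to two curves, each with a logarithmic branch point at infinity.
\begin{enumerate}[{Case} I:]
\item $\binom nm=t$. Here $m$ is approximately $\log t/\log n$.
\item $S(n,k)=S(n,k+1)$. Here $n$ is approximately $k\log k$.
\end{enumerate}

Section \ref{sec2} contains the counting bound common to both cases, and Sections \ref{sec3} and \ref{sec4} apply it. Each of these sections closes with the theorem it proves. Section \ref{sec5} tests the counting bound on examples, and Appendix \ref{app} treats the coefficients $\sigma_j$. All implied constants are absolute.

\section{Integer points and the jump across the cut}\label{sec2}
Let $L\ge400$ and $1\le h\le H$, and put
\begin{equation}\label{La}
\D=\{u\in\mathbb C:|u-L|\le L/2\},\qquad \La=\log\left(3+{H\over L}\right)+\log{H\over h}>1,\qquad \rho=e^{-2000}.
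\end{equation}
Let $g$ be analytic on $\D$ with $|g|\le H$. We regard $g(\log X)$ as a multivalued function of $X$, and assume that its branches are separated on the circle $|X|=e^L$; namely,
\begin{equation}\label{jump}
|g(u)-g(v)|\ge{h\over L}|u-v|\quad\text{if}\quad \re u=\re v=L,\quad |\im u|,|\im v|\le{L\over10},\quad u-v\in2\pi i\Z.
\end{equation}
We shall count the pairs of integers $(X,Y)$ with $X\ge1$ and
\begin{equation}\label{near}
|\log X-L|\le\rho L,\qquad |Y-g(\log X)|\le e^{-L^3\La}.
\end{equation}
Suppose that there are $K=\lceil L\La\rceil$ such pairs $(X_i,Y_i)$. We will reach a contradiction.

First, we move the curve so that it passes through these points. The $X_i$ are distinct, because $e^{-L^3\La}<1/2$. Hence the numbers $u_i=\log X_i$ differ from each other by at least $e^{-2L}$. Let $r$ be the polynomial of degree less than $K$ with $r(u_i)=Y_i-g(u_i)$. Lagrange's formula gives
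\[
|r(u)|\le Ke^{-L^3\La}(Le^{2L})^K\le{1\over L},\qquad u\in\D,
\]
since $\log[LK(Le^{2L})^K]\le5LK\le10L^2\La$. Thus the function $G=g+r$ satisfies $G(u_i)=Y_i$ and $|G|\le2H$. For $u,v$ as in \eqref{jump}, either $u=v$ or $h|u-v|\ge2\pi$, so that
\begin{equation}\label{jumpG}
|G(u)-G(v)|\ge{h\over2L}|u-v|.
\end{equation}

Next, we place the points on an algebraic curve. We use an interpolation determinant as in \cite{BP,La}, with binomial polynomials in place of powers, a device due to Fel'dman \cite{Fe}. Put
\[
a=\lfloor L/100\rfloor,\qquad b=\lceil\La\rceil,\qquad D=ab,
\]
and note that $a-1\ge L/200$ and $L\La\le200D$. Consider the $D$ functions
\[
\phi_{pq}(u)=\binom{G(u)}pe^{qu},\qquad 0\le p<a,\quad 0\le q<b.
\]
They take integer values at every $u_i$. On $\D$ we have $|e^{qu}|\le e^{3L\La/2}$ and
\[
\left|\binom{G(u)}p\right|\le\prod_{l=1}^a{2H+l\over l}\le\left[e\left(1+{2H\over a}\right)\right]^a\le e^{a(7+\La)}\le e^{L\La/10}.
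\]
Therefore $|\phi_{pq}|\le e^{2L\La}$. Choose any $D$ of the points $u_i$, and form the $D\times D$ determinant
\[
\Delta(z)=\det\big[\phi_{pq}(L+z(u_i-L))\big],\qquad |z|\le{1\over2\rho}.
\]
Expand the $\phi_{pq}$ in Taylor series about $L$ and use multilinearity. Only the terms with $D$ distinct exponents survive, so $\Delta$ vanishes at $z=0$ to order at least $D(D-1)/2$. Also $|\Delta(z)|\le D^De^{2DL\La}$. By Schwarz's lemma,
\[
|\Delta(1)|\le(2\rho)^{D(D-1)/2}D^De^{2DL\La}\le\left[(2\rho)^{1/4}e^{401}\right]^{D^2}<1.
\]
As $\Delta(1)$ is an integer, it is zero. The $K\times D$ matrix $[\phi_{pq}(u_i)]$ thus has rank less than $D$. Consequently, there is a nonzero polynomial $P(X,Y)$, of degree less than $b$ in $X$ and less than $a$ in $Y$, such that
\[
\Phi(u)=P(e^u,G(u))
\]
vanishes at $u_1,\dots,u_K$.

It remains to bound the number of zeros of $\Phi$. As in the theory of exponential polynomials \cite{Ti}, we compare its size on two discs. Normalize $P$ so that
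\[
\max\{|P(X,Y)|:|X|\le e^L,\ |Y|\le2H\}=1.
\]
The maximum principle, applied in the variable $1/X$, gives $|P(X,Y)|\le(|X|e^{-L})^{b-1}$ for $|X|\ge e^L$ and $|Y|\le2H$. Hence
\begin{equation}\label{upper}
|\Phi(u)|\le e^{L\La/2},\qquad u\in\D.
\end{equation}

For a lower bound we cross the cut. The maximum of $|P|$ is attained at a point $(X_*,Y_*)$ with $X_*=e^{L+i\theta}$ and $0\le\theta<2\pi$. The numbers
\[
v_l=L+i(\theta+2\pi l),\qquad 0\le l<a,
\]
are the logarithms of $X_*$ on $a$ consecutive sheets, and $0\le\im v_l\le L/10$. So $\Phi(v_l)$ is the value of the single polynomial $P(X_*,\cdot)$ at the node $G(v_l)$. By \eqref{jumpG}, these nodes satisfy $|G(v_l)-G(v_{l'})|\ge\pi h|l-l'|/L$. Lagrange's formula now yields
\begin{align*}
1=|P(X_*,Y_*)|&\le\sum_{l=0}^{a-1}|\Phi(v_l)|\prod_{l'\ne l}{|Y_*-G(v_{l'})|\over|G(v_l)-G(v_{l'})|}\\
&\le\max_l|\Phi(v_l)|\left({4HL\over\pi h}\right)^{a-1}\sum_{l=0}^{a-1}{1\over l!\,(a-1-l)!}
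=\max_l|\Phi(v_l)|\,{(8HL/\pi h)^{a-1}\over(a-1)!}.
\end{align*}
Since $(a-1)!\ge((a-1)/e)^{a-1}$ and $a-1\ge L/200$, the last fraction is at most $(1400H/h)^a\le e^{L\La/10}$. Thus one of the points $v_l$, say $v$, satisfies
\begin{equation}\label{lower}
|\Phi(v)|\ge e^{-L\La/10}.
\end{equation}
The disc $|u-v|\le2L/5$ lies in $\D$, and all the $u_i$ lie in the concentric disc of radius $L/5$. Jensen's formula, together with \eqref{upper} and \eqref{lower}, gives $K\log2\le3L\La/5$. This contradicts $K\ge L\La$, and we have proved the following theorem.

\begin{thm}\label{count}
Let $L\ge400$ and $1\le h\le H$, and define $\D$, $\La$ and $\rho$ by \eqref{La}. Suppose that $g$ is analytic on $\D$, that $|g|\le H$ there, and that \eqref{jump} holds. Then fewer than $L\La$ pairs of integers $(X,Y)$ with $X\ge1$ satisfy \eqref{near}.
\end{thm}

\section{Case I: $\binom nm=t$}\label{sec3}
Put $T=\log t$, which we may assume to be large. By symmetry it suffices to consider $m\le n/2$. For each $m$ there is at most one $n$, so at most $\sqrt T$ solutions have $m<\sqrt T$. We now fix $M\ge\sqrt T$ and count the solutions with $M\le m\le n/2$. The inequalities $(n/m)^m\le\binom nm\le n^m$ show that
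\begin{equation}\label{size}
m\log(n/m)\le T\le m\log n,\qquad m\le2T.
\end{equation}

For small $n$ we use the following theorem of \cite{MRSTT}: \emph{if $0<\delta<1$ and $t$ is sufficiently large in terms of $\delta$, then $\binom nm=t$ has at most two solutions with $\exp((\log n)^{2/3+\delta})\le m\le n/2$.} If $\log n\le1000\log T$, then \eqref{size} gives
\[
m\ge{T\over1000\log T}\ge\exp\big((\log n)^{3/4}\big).
\]
Hence there are at most two solutions in this range.

Assume from now on that $\log n>1000\log T$. Then $\log m\le2\log T\le(\log n)/500$, and \eqref{size} implies
\begin{equation}\label{msize}
{T\over\log n}\le m\le{500\over499}\,{T\over\log n}.
\end{equation}
In particular, $\log n\le2T/M$. Each remaining solution therefore satisfies
\begin{equation}\label{window}
(1-\rho)L\le\log n\le L
\end{equation}
for one of the numbers
\begin{equation}\label{Li}
L={2T\over M}(1-\rho)^i,\qquad i=0,1,2,\dots,\qquad 1000\log T\le L\le2\sqrt T.
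\end{equation}

Fix such an $L$, and truncate \eqref{bin} after $J=\lceil T^2\rceil$ terms. The coefficients $\sigma_j$ are polynomials, so we may define
\[
F(u,y)=uy-T-R(u,y),\qquad R(u,y)=\log\Gamma(y+1)+\sum_{j=1}^J{\sigma_j(y)\over j}e^{-ju}
\]
for complex $u$ and $\re y>0$. At a solution $(n,m)$, the value of $F$ is the remainder of the series. Since $\sigma_j(m)\le m^{j+1}$ and $m/n\le2T^{-999}$, we have
\begin{equation}\label{rem1}
0\le F(\log n,m)=\sum_{j>J}{\sigma_j(m)\over jn^j}\le2m\left({m\over n}\right)^{J+1}\le e^{-J}.
\end{equation}

We next solve $F(u,y)=0$ for all $u\in\D$. Let $y$ lie in the disc
\begin{equation}\label{ydisc}
\left|y-{T\over u}\right|\le{T\over4|u|}.
\end{equation}
Then $|\arg y|\le\pi/6+\arcsin(1/4)<\pi/3$ and
\[
{\sqrt T\over4}\le{T\over2L}\le|y|\le{5T\over2L}\le T.
\]
Stirling's formula gives $|\log\Gamma(y+1)|\le2|y|\log T$. In Appendix \ref{app} we show that $|\sigma_j(y)|\le|y|(|y|+j)^j$. Since $(|y|+J)|e^{-u}|\le3T^2\cdot T^{-500}\le1/2$, the sum in $R$ has modulus at most $|y|$. Consequently,
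\begin{equation}\label{Rbound}
|R(u,y)|\le3|y|\log T\le{T\over125}.
\end{equation}
On the boundary of \eqref{ydisc} we have $|uy-T|=T/4$. By Rouch\'e's theorem, $F(u,\cdot)$ has exactly one zero $g(u)$ in this disc. The zero is simple, so $g$ is analytic on $\D$. It follows from \eqref{Rbound} that
\begin{equation}\label{gapprox}
\left|g(u)-{T\over u}\right|\le{T\over125|u|}\le{2T\over125L},\qquad u\in\D.
\end{equation}

We now check the hypotheses of Theorem \ref{count}. By \eqref{gapprox}, $|g|\le3T/L$. Let $u=L(1+is)$ with $-1/10\le s\le1/10$. Cauchy's estimate on the disc of radius $2L/5$ about $u$ gives $|g'(u)+T/u^2|\le T/(25L^2)$. Therefore
\[
-\re g'(u)\ge{T\over L^2}\left({1-s^2\over(1+s^2)^2}-{1\over25}\right)\ge{T\over2L^2}.
\]
Integrating along the vertical segment, we obtain \eqref{jump}. The parameters are
\[
H={3T\over L},\qquad h={T\over2L},\qquad \La=\log\left(18+{18T\over L^2}\right).
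\]

To see that the solutions lie near the curve, consider $F(u,y)/(y-g(u))$. As a function of $y$, it has no zero in the disc \eqref{ydisc}. On the boundary its modulus is at least $(T/5)/(T/2|u|)\ge1$. By the minimum principle, $|y-g(u)|\le|F(u,y)|$ throughout the disc. If $(n,m)$ is a solution satisfying \eqref{window} and $u=\log n$, then $m$ lies in this disc by \eqref{msize}. Hence \eqref{rem1} gives
\[
|m-g(\log n)|\le e^{-J}\le e^{-L^3\La},
\]
because $L^3\La\le8T^{3/2}\log(36T)\le T^2$.

Theorem \ref{count}, with $(X,Y)=(n,m)$, shows that fewer than $L\log(18+18T/L^2)$ solutions satisfy \eqref{window}. Summing over \eqref{Li}, we get at most
\[
{2T\over M}\sum_{i=0}^\infty(1-\rho)^i\left\{\log\left(18+{9M^2\over2T}\right)+2i\log{1\over1-\rho}\right\}
=O\left({T\over M}\log\left(2+{M^2\over T}\right)\right)
\]
solutions. For $M=\sqrt T$ this is $O(\sqrt T)$. Bounded values of $t$ only affect the implied constants, and so we arrive at our first main result.

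\begin{thm}\label{thm1}
For all integers $t\ge2$,
\[
N(t)=O\big(\sqrt{\log t}\big).
\]
Moreover, for every $M\ge\sqrt{\log t}$, the number of solutions of $\binom nm=t$ with $M\le m\le n/2$ is
\[
O\left(1+{\log t\over M}\log\left(2+{M^2\over\log t}\right)\right).
\]
\end{thm}

\section{Case II: $S(n,k)=S(n,k+1)$}\label{sec4}
Let $n$ be a large exceptional integer, and let $k$ be the smallest index at which $S(n,\cdot)$ is maximal. Each row is log-concave \cite{Lieb}, so $S(n,k)=S(n,k+1)$. We use the following theorem of Yu \cite{Yu}: \emph{if $n\ge2$ and $w>0$ is defined by $we^w=n$, then $\lfloor e^w\rfloor-2\le k\le\lfloor e^w\rfloor+1$.} It implies
\begin{equation}\label{mode}
n=k\log k+O(\log k).
\end{equation}
Let $L$ be large, and consider the exceptional $n$ for which
\begin{equation}\label{window2}
(1-\rho)L\le\log k\le L.
\end{equation}

Introduce variables $u$ and $s$ by
\[
X=e^u,\qquad Y=e^u(u+s),
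\]
and put
\[
\alpha_j=\binom Xj\left(1-{j\over X}\right)^Y,\qquad
\beta_j={1\over X+1}\binom{X+1}j\left(1-{j-1\over X}\right)^Y.
\]
When $(X,Y)=(k,n)$ and $u=\log k$, we have $|s|\le1/4$ by \eqref{mode}. In this case \eqref{stir} gives
\begin{equation}\label{zero}
0={k!\over k^n}\big[S(n,k+1)-S(n,k)\big]=\sum_{j=0}^k(-1)^j(\beta_j-\alpha_j).
\end{equation}
We truncate the sum at $J=\lceil L^5\rceil<k$, and write
\[
F(u,s)=\sum_{j=0}^J(-1)^j(\beta_j-\alpha_j).
\]
At the point $(k,n)$, the inequality $1-z\le e^{-z}$ shows that, for $1\le j\le k$,
\[
0\le\alpha_j\le{e^{-js}\over j!}\le{3^j\over j!},\qquad
0\le\beta_j\le{(1+1/k)^{j-1}e^{-(j-1)s}\over j!}\le{3^j\over j!}.
\]
Thus \eqref{zero} yields the error bound
\begin{equation}\label{rem2}
|F(u,s)|\le2\sum_{j>J}{3^j\over j!}\le e^{-J}.
\end{equation}

Now let $u\in\D$ and $|s|\le1$ be complex. Then $|X|\ge e^{L/2}>2J$. If the powers in $\alpha_j$ and $\beta_j$ are defined by the principal logarithm, $F$ is analytic in both variables. For $|j|\le J$ we have
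\[
Y\log\left(1-{j\over X}\right)=-j(u+s)+O(LJ^2e^{-L/2}).
\]
For $0\le j\le J$, both $\binom Xj$ and $\binom{X+1}j$ equal $(X^j/j!)[1+O(J^2e^{-L/2})]$. Since $X^je^{-ju}=1$ on every sheet, it follows that
\[
\alpha_j={e^{-js}\over j!}\big[1+O(e^{-L/3})\big],\qquad
\beta_j={e^{-(j-1)s}\over j!}\big[1+O(e^{-L/3})\big].
\]
Summing over $j$, we obtain
\begin{equation}\label{Fapprox}
F(u,s)=(e^s-1)\exp(-e^{-s})+O(e^{-L/3}),\qquad u\in\D,\quad|s|\le1.
\end{equation}
The main term has a simple zero at $s=0$ and no other zero in $|s|\le1$. By Rouch\'e's theorem, $F(u,\cdot)$ has exactly one zero $s(u)$ in this disc. It is analytic on $\D$, and $s(u)=O(e^{-L/3})$. The minimum principle, applied to $F(u,s)/(s-s(u))$, gives
\begin{equation}\label{stable}
|s-s(u)|=O(|F(u,s)|),\qquad|s|\le1.
\end{equation}

Define
\[
g(u)=e^u[u+s(u)].
\]
Then $|g|\le e^{2L}$ on $\D$. If $u$ and $v$ are distinct points as in \eqref{jump}, then $e^u=e^v$ and $|u-v|\ge2\pi$, so
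\[
|g(u)-g(v)|=e^L|u-v+s(u)-s(v)|\ge{e^L\over2}|u-v|.
\]
We may therefore take $H=e^{2L}$ and $h=e^L$, which gives $\La\le3L$. For an exceptional $n$ satisfying \eqref{window2}, the estimates \eqref{rem2} and \eqref{stable} show that
\[
|n-g(\log k)|=O(e^{L-J}),
\]
and this is less than $e^{-3L^4}\le e^{-L^3\La}$ for large $L$.

By Theorem \ref{count}, with $(X,Y)=(k,n)$, fewer than $3L^2$ exceptional $n$ satisfy \eqref{window2}. Finally, we sum over the values $L=(1-\rho)^i\log x$ that exceed a sufficiently large absolute constant. The integers $n\le x$ not covered in this way have bounded $k$, and by \eqref{mode} their number is bounded. This proves our second main result.

\begin{thm}\label{thm2}
For $x\ge2$, the number of integers $n\le x$ for which $\max_kS(n,k)$ is attained at two values of $k$ satisfies
\[
E(x)=O\big((\log x)^2\big).
\]
\end{thm}

\section{Examples}\label{sec5}
Two elementary curves show what can be expected from Theorem \ref{count}. First take $g(u)=u/\log2$, with $H=3L$ and $h=L$. The theorem gives the upper bound $L\log18$. On the other hand, the points $(2^Y,Y)$ provide at least $2\rho L/\log2-1$ solutions of \eqref{near}. So the bound has the correct order of magnitude when $H$ and $h$ are comparable to $L$.

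Next take $g(u)=e^{u/2}$. For large $L$, the points $(Y^2,Y)$ provide more than $e^{L/2}$ solutions of \eqref{near}. Here \eqref{jump} fails, because $g$ returns to its original branch after two crossings of the cut. Some condition on the jumps is therefore necessary.

The first example also indicates where the proof of Theorem \ref{thm1} stops. The critical solutions have both $m$ and $\log n$ of order $\sqrt{\log t}$, and for them $H$ and $h$ are comparable to $L$. Hence the exponent $1/2$ cannot be lowered by a general improvement of Theorem \ref{count}. Further information about the binomial coefficients would be needed.

\appendix
\section{The coefficients $\sigma_j$}\label{app}
The Bernoulli numbers are determined by $B_0=1$ and the recurrence
\[
{B_l\over l!}=-\sum_{i=0}^{l-1}{1\over(l+1-i)!}\,{B_i\over i!},\qquad l\ge1.
\]
Since $\sum_{r\ge2}1/r!<1$, induction gives $|B_l|\le l!$. For $j\ge1$, the polynomial that interpolates the power sums in \eqref{bin} is
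\[
\sigma_j(y)=\int_0^y\sum_{l=0}^j\binom jlB_lz^{j-l}\,dz.
\]
For instance, $\sigma_1(y)=y(y-1)/2$ and $\sigma_2(y)=y(y-1)(2y-1)/6$. As $|B_l|\le l!\le j^l$ for $l\le j$, the integrand has modulus at most $(|z|+j)^j$. Integrating along the segment from $0$ to $y$, we find that
\[
|\sigma_j(y)|\le|y|(|y|+j)^j
\]
for every complex $y$. This is the estimate used in Section \ref{sec3}.

\begin{thebibliography}{99}
\bibitem{AEH} H. L. Abbott, P. Erd\H{o}s and D. Hanson, On the number of times an integer occurs as a binomial coefficient, \emph{Amer. Math. Monthly} 81 (1974), 256--261.
\bibitem{BNZ} G. Binyamini, D. Novikov and B. Zak, Wilkie's conjecture for Pfaffian structures, \emph{Ann. of Math.} 199 (2024), 795--821.
\bibitem{BP} E. Bombieri and J. Pila, The number of integral points on arcs and ovals, \emph{Duke Math. J.} 59 (1989), 337--357.
\bibitem{BJ} G. Boxall and G. Jones, Algebraic values of certain analytic functions, \emph{Int. Math. Res. Not.} (2015), 1141--1158.
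\bibitem{CP} E. R. Canfield and C. Pomerance, On the problem of uniqueness for the maximum Stirling number(s) of the second kind, \emph{Integers} 2 (2002), A01.
\bibitem{Er} P. Erd\H{o}s, On a conjecture of Hammersley, \emph{J. London Math. Soc.} 28 (1953), 232--236.
\bibitem{Fe} N. I. Fel'dman, Improved estimate for a linear form of the logarithms of algebraic numbers, \emph{Mat. Sb.} 77 (1968), 423--436.
\bibitem{Kane} D. M. Kane, Improved bounds on the number of ways of expressing $t$ as a binomial coefficient, \emph{Integers} 7 (2007), A53.
\bibitem{KMR} G. Kemkes, D. Merlini and B. Richmond, Maximum Stirling numbers of the second kind, \emph{Integers} 8 (2008), A27.
\bibitem{La} M. Laurent, Linear forms in two logarithms and interpolation determinants, \emph{Acta Arith.} 66 (1994), 181--199.
\bibitem{Lieb} E. H. Lieb, Concavity properties and a generating function for Stirling numbers, \emph{J. Combin. Theory} 5 (1968), 203--206.
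\bibitem{Ma} D. Masser, Rational values of the Riemann zeta function, \emph{J. Number Theory} 131 (2011), 2037--2046.
\bibitem{MRSTT} K. Matom\"aki, M. Radziwi\l\l, X. Shao, T. Tao and J. Ter\"av\"ainen, Singmaster's conjecture in the interior of Pascal's triangle, \emph{Q. J. Math.} 73 (2022), 1137--1177.
\bibitem{SNWW} W. Shi, G. Nemes, X.-S. Wang and R. Wong, Error bounds for the asymptotic expansions of the Hermite polynomials, arXiv:2109.01054.
\bibitem{Si} D. Singmaster, How often does an integer occur as a binomial coefficient?, \emph{Amer. Math. Monthly} 78 (1971), 385--386.
\bibitem{Ti} R. Tijdeman, On the number of zeros of general exponential polynomials, \emph{Indag. Math.} 33 (1971), 1--7.
\bibitem{We} H. Wegner, \"Uber das Maximum bei Stirlingschen Zahlen zweiter Art, \emph{J. Reine Angew. Math.} 262/263 (1973), 134--143.
\bibitem{Yu} Y. Yu, Bounds on the location of the maximum Stirling numbers of the second kind, \emph{Discrete Math.} 309 (2009), 4624--4627.
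\end{thebibliography}

\end{document}
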